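\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
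\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Curvature bounds for collapsed manifolds via critical points of Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a priori integral curvature bounds that need no lower bound on the volume. On a complete $n$-manifold with $\Ric\ge-(n-1)$, the integral of $|\Ric|^p$ over a unit ball is at most $C(n,p)$ for every $p<1$. This range is optimal for $n\ge3$. If $|\Ric|\le n-1$, the full curvature tensor obeys such a bound with an exponent $p(n)>1$. Both estimates come from a codimension two theorem for possibly collapsed $\RCD(K,N)$ spaces, which we obtain by studying where the gradient of a Green function can vanish.
\end{abstract}

\tableofcontents

\section*{Introduction}

Bounds on the Ricci tensor control more curvature than linear algebra suggests, if control is understood in an integral sense. The main results of this kind rest on the theory of Gromov--Hausdorff limits begun by Cheeger--Colding, and they assume non collapsing, that is $\vol(B(o,1))\ge v>0$. Under this assumption, the singular set of a limit of $n$-manifolds has dimension at most $n-2$ when $\Ric\ge-(n-1)$, see \cite{CC}, and at most $n-4$ when $|\Ric|\le n-1$, see \cite{CN15}. Correspondingly, Jiang--Naber bound $\int|\Ric|^p$ for $p<1$ in the first case (see \cite{JN} and \cite[Section 2]{Na}), while Cheeger--Naber and Jiang--Naber bound $\int|\Rm|^p$ for $p\le2$ in the second \cite{CN15,JN}. All the constants depend on $v$.

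Much less is known under collapse. Collapsed limits, and more generally $\RCD(K,N)$ spaces, are rectifiable \cite{MN}. Their dimension is almost everywhere constant, by Colding--Naber \cite{CoN} and Bru\`e--Semola \cite{BS}, and Ren \cite{Ren} has recently shown that it is the same at all regular points. These theorems do not bound the dimension of the singular set, which can be larger than that of the regular set, as Pan--Wei discovered \cite{PW}. Curvature estimates for collapsed Einstein manifolds are available under additional hypotheses, on $\int|\Rm|^2$ in dimension four \cite{CT} or on the local fundamental group \cite{NZ}.

Yau \cite[Problem 9]{Yau} asked whether $\Ric\ge0$ forces $\int_{B(o,R)}\Scal=O(R^{n-2})$. The local form of the question, stated in \cite[Section 3]{Na}, is whether $\Ric\ge-(n-1)$ implies $\int_{B(o,1)}\Scal\le C(n)$. Petrunin \cite{Pe} proved this under a lower sectional curvature bound. Under a Ricci bound, Hao--Zhu \cite{HZ} and Xu \cite{Xu} have now found collapsed counterexamples in dimension three, hence in every dimension $n\ge3$ (see also \cite{Ch}). Our first result is that the estimate holds for every smaller exponent.

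\begin{theorem}[Lower Ricci bound]\label{thm:A}
Let $(M^n,g)$ be complete with $\Ric\ge-(n-1)$ and let $0<p<1$. Then
\[
\int_{B(o,1)}|\Ric|^p\di\vol\le C(n,p)\qquad\text{for every }o\in M.
\]
\end{theorem}

With a two-sided bound we control the whole curvature tensor, beyond the exponent one.

\begin{theorem}[Two-sided Ricci bound]\label{thm:B}
For every $n$ there are $p=p(n)>1$ and $C(n)$ such that, if $(M^n,g)$ is complete with $|\Ric|\le n-1$, then
\[
\int_{B(o,1)}|\Rm|^p\di\vol\le C(n)\qquad\text{for every }o\in M.
\]
\end{theorem}

In particular every complete Ricci flat manifold satisfies $\int_{B(o,R)}|\Rm|\le C(n)R^{n-2}$, whatever its topology and volume growth. The exponent $p(n)$ comes from a compactness argument and we do not determine its best value. It cannot exceed $3/2$ when $n\ge4$, so the non collapsed range does not survive (Remark \ref{rm:GH}). In neither theorem can integrals be replaced by averages, as products with small spheres or small K3 surfaces show.

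The two estimates are based on a structure theorem, whose simplest form is the following.

\begin{theorem}[Codimension two]\label{thm:C}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $2\le N<\infty$. Outside a set of Hausdorff dimension at most $N-2$, every tangent cone of $X$ splits off $\R^{\lfloor N\rfloor-1}$.
\end{theorem}

It follows that the Cheeger--Colding bound $n-2$ on the dimension of the singular set holds for all Ricci limit spaces, collapsed or not (Corollary \ref{cor:sing}).

\medskip
We explain first why the non collapsed proofs do not apply. They use the volume ratio as a bounded monotone quantity. This makes the space almost conical at most scales, and nearby cone points then produce lines. Under collapse the logarithm of the volume ratio is unbounded and tangent cones need not be cones. In the examples of \cite{PW} there is a set of arbitrarily large dimension at whose points no tangent cone contains a line.

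On the other hand, integration by parts bounds $\int|\Ric|$ wherever $n-1$ harmonic functions have independent gradients, whatever the volume. By scaling, a bound for the $p$-th power of the curvature can tolerate an exceptional set of dimension less than $n-2p$. This leaves three questions:
\begin{itemize}
\item[i)] how large is the set where \emph{all} harmonic functions are critical?
\item[ii)] How does one pass from one harmonic function to several?
\item[iii)] What does an upper Ricci bound add at the threshold $n-2$?
\end{itemize}

Our answer to i), in Section \ref{sec:green}, is the main new point. As in \cite{BS}, the tool is the Green function $G$ of the Laplacian, but here we use the zeros of its gradient. Put the pole at a typical point $x$ of the set $S$ in question, and let $\gamma=\frac{N-2}{N-1}$. The function $|\nabla G|^\gamma$ is subharmonic away from $x$, a fact going back to Stein--Weiss \cite{SW}. It vanishes on $S\setminus\{x\}$, and it is $O(r^{2-N})$ at distance $r$ from $x$. If $S$ has dimension larger than $s>N-2$, Brownian motion reaches $B(x,r)$ before $S$ with probability $O(r^s)$ at suitable scales. The pole is then invisible to the maximum principle,  which forces $\nabla G$ to vanish at $x$ as well. This is incompatible with the unit flux of $G$. The actual proof is variational.

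Question ii) is treated in Section \ref{sec:reduction} by dimension reduction. For iii), we deduce from the slicing theorem of \cite{CN15} that oriented almost Ricci flat manifolds cannot collapse to an $(n-1)$-dimensional half-space. This improves the Bishop--Gromov exponent outside a small set, which moves the threshold in i) strictly below $n-2$ (Section \ref{sec:twosided}). Section \ref{sec:curv} contains an $\eps$-regularity theorem for collapsed balls and the proofs of the curvature bounds.

\section{Preliminaries}

We write $B(x,r)$ for open balls, and $\HH^s_\infty(E)$ for the infimum of $\sum r_i^s$ over all coverings of $E$ by balls of radii $r_i$. This content has the same null sets as $\HH^s$. If $\mu$ is a finite Borel measure on $X$ and $s,\Lambda>0$, the $5r$-covering lemma gives
\begin{equation}\label{eq:max}
\HH^s_\infty\big(\{x:\mu(B(x,r))>\Lambda r^s\text{ for some }r>0\}\big)\le5^s\mu(X)/\Lambda .
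\end{equation}
In particular $\sup_{r>0}r^{-s}\mu(B(x,r))<\infty$ for $\HH^s$-a.e.\ $x$. By \cite[2.10.19]{Fe}, an arbitrary set $E$ satisfies
\begin{equation}\label{eq:dens}
\limsup_{r\to0}r^{-s}\HH^s_\infty(E\cap B(x,r))>0\qquad\text{for $\HH^s$-a.e. }x\in E.
\end{equation}

Convergence of spaces is in the pointed measured Gromov--Hausdorff sense, with measures normalized on the unit ball about the base point. Manifolds are smooth, complete and connected. A convergent sequence $(M_j^n,o_j)$ is \emph{collapsed} if $\vol(B(o_j,1))\to0$, and \emph{non collapsed} if these volumes stay bounded away from zero.

\subsection{$\RCD(K,N)$ spaces}

Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with full support and $N<\infty$. It is proper and geodesic, and it satisfies the Bishop--Gromov inequality. Spheres are negligible, so averages on balls depend continuously on centre and radius. We use the following known facts, where $r\le1$ and $C=C(K,N)$.

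\begin{itemize}
\item[(P1)] The Poincar\'e inequality $\fint_B|f-\fint_Bf|\le Cr\fint_B|\nabla f|$ holds on balls of radius $r$ \cite{Ra}. Hence so do the strong minimum principle and the mean value inequality (see \cite{BB}): if $f\ge0$ and $\Delta f\ge-2|K|f-b$ weakly on $B(x,r)$, with $b\ge0$ constant, then
\[
\|f\|_{L^\infty(B(x,r/2))}\le C\Big(\fint_{B(x,r)}f\di\meas+br^2\Big).
\]
\item[(P2)] If $K=0$, the heat kernel satisfies, with $d=\dist(x,y)$ (see \cite{JLZ}),
\[
\frac{e^{-d^2/3t}}{C\meas(B(x,\sqrt t))}\le p_t(x,y),\qquad
p_t(x,y)+\sqrt t\,|\nabla p_t(x,\cdot)|(y)\le\frac{Ce^{-d^2/5t}}{\meas(B(x,\sqrt t))}.
\]
\item[(P3)] Functions with bounded Laplacian are locally Lipschitz, and a harmonic function $u$ on $B(x,r)$ has $|\nabla u|\le Cr^{-1}\sup|u|$ on $B(x,r/2)$ \cite{Ji}. If $u,v$ are harmonic, then $\nabla u\cdot\nabla v\in W^{1,2}_{\rm loc}$, with gradient bounded by $|\Hess u||\nabla v|+|\Hess v||\nabla u|$. Moreover $\frac12\Delta|\nabla u|^2\ge|\Hess u|^2+K|\nabla u|^2$ weakly \cite{Gi18}, whence
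\begin{equation}\label{eq:hess}
\int_{B(x,r/2)}|\Hess u|^2\di\meas\le Cr^{-2}\int_{B(x,r)}|\nabla u|^2\di\meas .
\end{equation}
If $K=0$ and $N>2$, the dimensional Bochner inequality of \cite{Han} and the refined Kato inequality give (see \cite[Section 3]{GV})
\begin{equation}\label{eq:kato}
\tfrac12\Delta|\nabla u|^2\ge\tfrac{N}{N-1}\big|\nabla|\nabla u|\big|^2 .
\end{equation}
\item[(P4)] Let $(X_j,z_j)\to(Y,z)$ be $\RCD(K,N)$ spaces, let $u$ be harmonic on $B(z,R)$, and let $R'<R$. Along a subsequence, there are harmonic functions on $B(z_j,R')$ converging to $u$ strongly in $W^{1,2}$ \cite{AH}. In particular, integrals of scalar products of gradients over converging smaller balls converge.
\item[(P5)] Let $(X_j,x_j)\to(Y,y)$ be $\RCD(-\eps_j,N)$ spaces with $\eps_j\to0$. Let $u_j:B(x_j,R_j)\to\R^k$ be harmonic, with $R_j\to\infty$ and $u_j(x_j)=0$. Assume that $\fint_{B(x_j,R)}|\nabla u_j^a\cdot\nabla u_j^b-\delta_{ab}|\to0$ for all $a,b$ and $R\ge1$. Then $Y=\R^k\times Z$ as metric measure spaces, where $Z$ is a point or an $\RCD(0,N-k)$ space, and $u_j$ subconverges locally uniformly to the projection on $\R^k$. This is the functional form of the splitting theorem \cite{Gi13}, see \cite{BPS}.
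\end{itemize}

\subsection{Manifolds with bounded Ricci curvature}

A collapsed limit of $n$-manifolds with $\Ric\ge-(n-1)$ has Hausdorff dimension at most $n-1$ \cite[Theorem 3.1]{CC}. Its tangent cones are again collapsed limits, by a diagonal argument.

In the non collapsed case we rely on the codimension four theorem \cite{CN15}, together with \cite{An}. The harmonic radius always refers to the $C^{1,1/2}$ norm of the metric.

\begin{theorem}\label{thm:CN}
If $|\Ric|\le n-1$ and $\vol(B(o,1))\ge v>0$, then $\int_{B(o,1)}|\Rm|^p\le C(n,v,p)$ for $0<p<2$. A limit of such manifolds has singular set of dimension at most $n-4$. Near regular points the harmonic radii are bounded below and the convergence is $C^{1,\alpha}$. If $\sup|\Ric|\to0$, the regular set is smooth and Ricci flat.
\end{theorem}

For a harmonic map $u=(u^1,\dots,u^k)$ we set
\[
E_u:=(\nabla u^a\cdot\nabla u^b)_{a,b},\quad E_u(x,r):=\fint_{B(x,r)}E_u,\quad h_u(x,r):=\Big(r^2\fint_{B(x,r)}|\Hess u|^2\Big)^{1/2}.
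\]
The map is \emph{$\eps$-splitting} on $B(x,r)$ if $|\nabla u^a|\le1+\eps$ there, $\fint_{B(x,r)}|E_u-I|^2\le\eps^2$ and $h_u(x,r)\le\eps$. Suppose that manifolds with $\Ric\ge-\eps_j\to0$ converge to a product $\R^k\times Z$. Then there are $\delta_j$-splitting maps $B(o_j,2)\to\R^k$ with $\delta_j\to0$ (see \cite[Section 1]{CN15}). The next statement is the slicing theorem of \cite{CN15}. It has no volume hypothesis.

\begin{theorem}\label{thm:slice}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Let $\Ric\ge-\delta$, and let $u:B(o,2)\to\R^{n-2}$ be $\delta$-splitting with $u(o)=0$. Then, for all $y$ in the unit ball of $\R^{n-2}$ outside a set of measure at most $\eps$:
\begin{itemize}
\item[(i)] $u^{-1}(y)$ is nonempty;
\item[(ii)] for every $x\in u^{-1}(y)\cap B(o,1)$ and $r\le1/4$, there is $A\in GL(n-2)$ such that $Au$ is $\eps$-splitting on $B(x,r)$.
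\end{itemize}
\end{theorem}

\subsection{Harmonic maps of full rank}

\begin{definition}
For an $\RCD(K,N)$ space $X$ and $1\le k\le N$, let $\GG_k(X)$ be the set of points $x$ near which there is a harmonic map $u$ into $\R^k$ with
\begin{equation}\label{eq:G}
\limsup_{r\to0}\lambda_{\min}(E_u(x,r))>0,
\end{equation}
where $\lambda_{\min}$ is the least eigenvalue. We put $\GG_0(X):=X$.
\end{definition}

Countably many maps suffice in this definition. Let $z$ range in a countable dense set and $R$ in $\mathbb Q\cap(0,1/8)$. Let $u$ range in a countable set of harmonic maps $B(z,8R)\to\R^k$ that is dense for locally uniform convergence. By the gradient estimate in (P3), every $x\in\GG_k(X)$ lies in $B(z,R)$ and satisfies \eqref{eq:G} for one of these triples $(z,R,u)$. We call them a \emph{test family}.

Propagation of splitting by maximal function estimates is a standard device, see \cite{CN15,BPS}. We need it in the form of the next two lemmas.

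\begin{lemma}\label{lem:persist}
There are $C,\bar\eps>0$, depending on $K,N$, such that the following holds for $u$ harmonic on $B(x,R)$, $R\le1$. For $r\le R$,
\begin{equation}\label{eq:poinc}
\fint_{B(x,r)}|E_u-E_u(x,r)|\di\meas\le Ch_u(x,r)|E_u(x,r)|^{1/2}.
\end{equation}
If $|E_u(x,R)-I|+\sum_{i=0}^Jh_u(x,2^{-i}R)\le\eps\le\bar\eps$, then $\fint_{B(x,r)}|E_u-I|\le C\eps$ for $2^{-J}R\le r\le R$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:poinc} follows from (P1), (P3) and Cauchy--Schwarz. By doubling, its right hand side also bounds $|E_u(x,r')-E_u(x,r)|$ for $r/2\le r'\le r$, up to a constant. Sum over dyadic radii. If $\bar\eps$ is small, the bound $|E_u(x,2^{-i}R)-I|\le1$ is preserved at each step.
\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
Let $(X_j,\dist_j,\meas_j,o_j)\to(Y,\dist,\meas,o)$ be $\RCD(K,N)$ spaces and let $0<s'<s$. Assume that
\begin{equation}\label{eq:hyp}
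y\in\GG_k(Y)\quad\text{and}\quad\lim_{r\to0}r^{-s'-2}\meas(B(y,r))=\infty
\end{equation}
for $\HH^s$-a.e.\ $y\in Y$. Given $\eta,\delta>0$, there are finitely many radii $r_a\in(0,\delta)$, independent of $j$, such that the following holds along a subsequence. There are Borel sets $U_{j,a}\subset B(o_j,1)$ with
\[
\diam U_{j,a}\le r_a/10,\qquad\HH^s_\infty\Big(B(o_j,1)\setminus\bigcup_aU_{j,a}\Big)\le\eta,
\]
and maps $u=u_{j,a}$ into $\R^k$ such that, for every $x\in U_{j,a}$:
\begin{itemize}
\item[(i)] $u$ is harmonic on $B(x,r_a)$ and $|E_u(x,r_a)-I|\le\delta$;
\item[(ii)] $\int_{B(x,r)}|\Hess u|^2\di\meas_j\le\delta r^{s'}$ for all $0<r\le r_a$;
\item[(iii)] $\meas_j(B(x,r_a))\ge r_a^{s'+2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(z_\alpha,R_\alpha,v_\alpha)_{\alpha\ge1}$ be a test family on $Y$. By (P4) and a diagonal argument, $v_\alpha$ is the limit of harmonic maps $v_{\alpha,j}$ on $B(z_{\alpha,j},5R_\alpha)$. Let $\mu_{\alpha,j}$ be the restriction of $|\Hess v_{\alpha,j}|^2\meas_j$ to $B(z_{\alpha,j},2R_\alpha)$. By \eqref{eq:hess} its mass is bounded in $j$. By \eqref{eq:max} there is $\Lambda_\alpha$, independent of $j$, such that
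\[
N_{\alpha,j}:=\{x:\mu_{\alpha,j}(B(x,r))>\Lambda_\alpha r^s\text{ for some }r>0\}
\]
has content at most $2^{-\alpha-1}\eta$.

Let $y$ satisfy \eqref{eq:hyp}. There are $\alpha$ and $\lambda>0$ such that $y\in B(z_\alpha,R_\alpha)$ and $E_{v_\alpha}(y,r)\ge\lambda I$ for arbitrarily small $r$. Choose such a radius $r_y<\min\{\delta,R_\alpha/2\}$ with
\[
\Lambda_\alpha\lambda^{-1}r_y^{s-s'}\le\delta,\qquad\meas(B(y,r_y))>r_y^{s'+2},
\]
and put $T_y:=E_{v_\alpha}(y,r_y)^{-1/2}$. By continuity there is $t_y<r_y/100$ such that (i) and (iii) hold strictly, for the map $T_yv_\alpha$ and the radius $r_y$, at all points of $\bar B(y,2t_y)$.

The points failing \eqref{eq:hyp} are covered by balls $B(w_i,\rho_i)$ with $\sum(2\rho_i)^s\le\eta/2$. By compactness, finitely many of these and finitely many balls $B(y_a,t_{y_a})$ cover $\bar B(o,1)$. For large $j$, the balls with approximating centres $w_{i,j},y_{a,j}$ and doubled radii cover $B(o_j,1)$. With $\alpha$ the index attached to $y_a$, set
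\[
r_a:=r_{y_a},\qquad u_{j,a}:=T_{y_a}v_{\alpha,j},\qquad U_{j,a}:=B(o_j,1)\cap B(y_{a,j},2t_{y_a})\setminus N_{\alpha,j}.
\]
Then (i) and (iii) hold for large $j$ by convergence, and (ii) holds by the choice of $r_a$.
\end{proof}

\section{Non degeneracy of harmonic maps}

In this section we bound the size of $X\setminus\GG_k(X)$. We keep track of the decay exponent $D$ of the measure of small balls. Bishop--Gromov gives $D=N$, and a two-sided Ricci bound will give a smaller value.

\subsection{Critical points of the Green function}\label{sec:green}

\begin{proposition}\label{prop:green}
Let $(Z,\dist,\meas)$ be an $\RCD(0,N)$ space, not a point, with $N>2$. Put $\gamma:=\frac{N-2}{N-1}$, and let $1<D\le N$ and $s>\gamma(D-1)$. Then the set
\[
S:=\Big\{z\in Z\setminus\GG_1(Z):\ \liminf_{r\to0}r^{-D}\meas(B(z,r))>0\Big\}
\]
is $\HH^s$-negligible.
\end{proposition}

\begin{proof}
Since $D\le N$, we have $s>\gamma(D-1)\ge D-2$. Suppose $\HH^s(S)>0$. Choose $R<\min\{1,\diam Z\}/10$ and $z_0$ such that $F:=S\cap B(z_0,R)$ has $\HH^s(F)>0$, and let $\Omega:=B(z_0,4R)$.

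We shall construct a barrier $g$ vanishing on $F$, estimate its decay at a typical $x\in F$, and show that it dominates $|\nabla G|^\gamma$, where $G$ has its pole at $x$. Constants may depend on everything except $r$, $t$ and $i$. Suprema are essential suprema.

\textbf{Step 1. The barrier.} Let $\mathcal V$ be the closure in $W^{1,2}(Z)$ of the bounded Sobolev functions that have compact support in $\Omega$ and vanish in a neighbourhood of $F$. This space is stable under Lipschitz truncations fixing $0$. Its bounded elements can be multiplied by Lipschitz functions.

Since $Z\setminus\bar\Omega\ne\emptyset$, the Dirichlet energy is coercive on $W^{1,2}_0(\Omega)$. So there is $g\in\mathcal V$ with
\begin{equation}\label{eq:g}
\int\nabla g\cdot\nabla\varphi\di\meas=\int\varphi\di\meas\qquad\text{for all }\varphi\in\mathcal V.
\end{equation}
Testing with the negative part gives $g\ge0$. For a Lipschitz $\psi\ge0$, test with $\psi\min\{g/\tau,1\}$ and let $\tau\downarrow0$. We get $\int\nabla g\cdot\nabla\psi\le\int_\Omega\psi$. Therefore
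\[
\omega:=\Delta g+\mathbf 1_\Omega\meas
\]
is a nonnegative measure on $Z$, finite and compactly supported. In particular $\Delta g\ge-1$, and $g$ is bounded by (P1). On $\Omega\setminus\bar B(z_0,R)$ we have $\Delta g=-1$, so there $g$ is continuous and strictly positive.

\textbf{Step 2. Decay at a typical point.} Take $g_i$ vanishing near $F$ with $\|g-g_i\|_{W^{1,2}}\le4^{-i}$. The measure
\[
\mu:=\omega+\mathbf 1_\Omega\meas+\sum_i4^i|\nabla(g-g_i)|^2\meas
\]
is finite. By \eqref{eq:max} we can fix $x\in F$ such that $\mu(B_r)\le Cr^s$ for all $r>0$, where $B_r:=B(x,r)$. Since $x\in S$, we also have $\meas(B_r)\ge cr^D$ for $r\le1$. Thus
\[
r^2\fint_{B_r}|\nabla(g-g_i)|^2\di\meas\le C4^{-i}r^{s+2-D}\qquad\text{for }r\le1.
\]
Summing the Poincar\'e inequality over dyadic radii gives $\limsup_{r\to0}|\fint_{B_r}(g-g_i)|\le C2^{-i}$. Each $g_i$ vanishes near $x$, so $\fint_{B_r}g\to0$. By (P1),
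\begin{equation}\label{eq:gto0}
\lim_{r\to0}\sup_{B_r}g=0.
\end{equation}
Consequently $P_tg(x):=\int p_t(x,\cdot)g\di\meas\to0$ as $t\to0$. By (P2) and the bound on $\omega(B_r)$,
\begin{equation}\label{eq:heat}
\frac{\mathrm d}{\mathrm dt}P_tg(x)\le\int p_t(x,\cdot)\di\omega\le\frac{Ct^{s/2}}{\meas(B_{\sqrt t})}.
\end{equation}

Fix $D'\in(D,s+2)$. Call $r<R/8$ \emph{good} if $\meas(B_t)\ge(t/r)^{D'}\meas(B_r)$ for all $t\le r$. The continuous function $t^{-D'}\meas(B_t)$ diverges at $0$, and its minimum points on small intervals $(0,r_0]$ are good. Hence there are arbitrarily small good radii. For such $r$, integration of \eqref{eq:heat} gives
\[
P_{r^2}g(x)\le CM_r,\qquad M_r:=\frac{r^{s+2}}{\meas(B_r)}.
\]
Note that $M_r\ge cr^2$, because $\meas(B_r)\le\mu(B_r)$. The lower bound in (P2) yields $\fint_{B_{8r}}g\le CM_r$. The mean value and Caccioppoli inequalities for $\Delta g\ge-1$ then give
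\begin{equation}\label{eq:gdecay}
\sup_{B_{4r}}g\le CM_r,\qquad r^2\fint_{B_{2r}}|\nabla g|^2\di\meas\le CM_r^2 .
\end{equation}

\textbf{Step 3. The Green function.} Let $f\in W^{1,2}_0(\Omega)$ solve $\Delta f=p_1(x,\cdot)$ in $\Omega$. It is locally Lipschitz. Set $G:=\int_0^1p_t(x,\cdot)\di t-f$. For every Lipschitz $\psi$ that is compactly supported in $\Omega$ and constant near $x$, the heat equation gives
\begin{equation}\label{eq:flux}
\int\nabla G\cdot\nabla\psi\di\meas=\psi(x).
\end{equation}
In particular $G$ is harmonic on $\Omega\setminus\{x\}$. From (P2), $\meas(B_r)\ge cr^D$ and $D>1$ we obtain
\begin{equation}\label{eq:gradG}
|\nabla G|\le C\dist(x,\cdot)^{1-D}\qquad\text{on }\bar B(z_0,3R).
\end{equation}

Put $q:=|\nabla G|^2$. Inequality \eqref{eq:kato} implies $\Delta q\ge(1-\frac\gamma2)|\nabla q|^2/(q+\eps)$ for every $\eps>0$. By the chain rule $(q+\eps)^{\gamma/2}$ is subharmonic on $\Omega\setminus\{x\}$, and so is
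\[
w:=\big((q+\eps)^{\gamma/2}-(2\eps)^{\gamma/2}\big)_+\le|\nabla G|^\gamma.
\]
If $z\in F\setminus\{x\}$, then $z\notin\GG_1(Z)$, so $\fint_{B(z,r)}q\to0$. Since $q$ is subharmonic, $q\le\eps$ near $z$. Thus $w$ vanishes in a neighbourhood of $F\setminus\{x\}$.

\textbf{Step 4. Removal of the pole.} By Step 1 there is $L$, independent of $\eps$, with $|\nabla G|^\gamma\le Lg$ on $\bar B(z_0,3R)\setminus B(z_0,2R)$. Let $v:=(w-Lg)_+$ on $B(z_0,3R)\setminus\{x\}$, extended by zero outside this ball.

The function $v$ is subharmonic on $Z\setminus\{x\}$. Indeed, let $\psi\ge0$ be Lipschitz with compact support in this set. Then $\varphi:=\psi\min\{v/\tau,1\}$ belongs to $\mathcal V$. By \eqref{eq:g},
\[
\int\min\{v/\tau,1\}\nabla v\cdot\nabla\psi\le\int\nabla v\cdot\nabla\varphi=\int\nabla w\cdot\nabla\varphi-L\int\varphi\le0,
\]
and we let $\tau\downarrow0$.

Let $r$ be good. Let $0\le\chi\le1$ be an $r^{-1}$-Lipschitz function equal to $0$ on $B_r$ and to $1$ outside $B_{2r}$. Since $\chi v\in\mathcal V$,
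\[
\int\chi v=\int\nabla g\cdot\nabla(\chi v)=\int\nabla(\chi g)\cdot\nabla v+\int(v\nabla g-g\nabla v)\cdot\nabla\chi .
\]
The first term on the right is nonpositive. Put $W_r:=r^{-\gamma(D-1)}$. By \eqref{eq:gradG} we have $v\le CW_r$ outside $B_{r/2}$, and Caccioppoli's inequality gives $r^2\int_{B_{2r}\setminus B_r}|\nabla v|^2\le C\meas(B_r)W_r^2$. With \eqref{eq:gdecay} we conclude that
\[
\int_{Z\setminus B_{2r}}v\di\meas\le Cr^{-2}\meas(B_r)M_rW_r=Cr^{s-\gamma(D-1)}.
\]
Letting $r\to0$ along good radii, we find $v=0$. Letting $\eps\to0$, we find $|\nabla G|^\gamma\le Lg$ on $B(z_0,3R)$.

\textbf{Step 5. Contradiction.} Take $y\ne x$ and $\ell:=\dist(x,y)$. For small $r$, the ball $B_{2r}$ lies in the annulus $B(y,\ell+2r)\setminus B(y,\ell-2r)$, so $\meas(B_{2r})\le Cr$ by Bishop--Gromov. Now \eqref{eq:flux} with $\psi=1-\chi$ gives
\[
1\le\frac{\meas(B_{2r})}{r}\sup_{B_{2r}}|\nabla G|\le C\Big(\sup_{B_{2r}}g\Big)^{1/\gamma},
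\]
contradicting \eqref{eq:gto0}.
\end{proof}

\subsection{Dimension reduction}\label{sec:reduction}

\begin{definition}
A metric measure space satisfies $(V_{s,D})$ if for every $\eta>0$ there is $c>0$ with the following property. For every ball $B(o,R)$ with $R\le1$, all $x\in B(o,R)$ outside a set of $\HH^s_\infty$-content at most $\eta R^s$ satisfy
\[
\meas(B(x,r))\ge c\,(r/R)^D\meas(B(o,R))\qquad\text{for all }r\le R.
\]
\end{definition}

By Bishop--Gromov, every $\RCD(K,N)$ space satisfies $(V_{s,N})$. Condition $(V_{s,D})$ implies that $\liminf_{r\to0}r^{-D}\meas(B(x,r))>0$ for $\HH^s$-a.e.\ $x$.

\begin{theorem}\label{thm:rank}
Let $X$ be an $\RCD(K,N)$ space and $k$ an integer with $0\le k<N-2$. Let $N-1\le D\le N$ and
\begin{equation}\label{eq:threshold}
s>D-2+\frac{N-D}{N-k-1}.
\end{equation}
Assume that $X$ and all its tangent cones satisfy $(V_{s,D})$. Then $\HH^s(X\setminus\GG_{k+1}(X))=0$, and at $\HH^s$-a.e.\ point every tangent cone splits off $\R^{k+1}$.
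\end{theorem}

\begin{proof}
For $0\le l\le k$, assumption \eqref{eq:threshold} holds also with $l$ in place of $k$, and it can be rewritten as
\begin{equation}\label{eq:threshold2}
s-l>\frac{N-l-2}{N-l-1}(D-l-1).
\end{equation}
Since $D-l>1$, we have $s>l$. We also have $s>D-2$.

\textbf{Step 1.} We claim that at $\HH^s$-a.e.\ $x\in\GG_l(X)$, $1\le l\le k+1$, every tangent cone splits off $\R^l$. Apply \eqref{eq:max} to the squared Hessians of the maps in a test family, and use $(V_{s,D})$. For $\HH^s$-a.e.\ $x\in\GG_l(X)$ we obtain a map $u$ satisfying \eqref{eq:G} and $h_u(x,r)^2\le C_xr^{s+2-D}$ for small $r$. By \eqref{eq:poinc}, $E_u(x,r)$ converges as $r\to0$, and the limit is positive definite. After a linear change of $u$ we have $\fint_{B(x,r)}|E_u-I|\to0$. The claim follows from (P5).

\textbf{Step 2.} We argue by induction. Suppose that $l\le k$ and $\HH^s(X\setminus\GG_l(X))=0$, while $\HH^s(X\setminus\GG_{l+1}(X))>0$. By \eqref{eq:dens} and Step 1 there are $x\in X$, $\eta>0$ and $R_j\to0$ such that the rescaled spaces $X_j:=(X,R_j^{-1}\dist,x)$ converge to a product $Y=\R^l\times Z$, and
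\begin{equation}\label{eq:contra}
\HH^s_\infty\big(B(x,1)\setminus\GG_{l+1}(X_j)\big)\ge3\eta\qquad\text{in }X_j.
\end{equation}

We check that $\HH^s(Y\setminus\GG_{l+1}(Y))=0$. This is clear if $Z$ is a point, since $s>l$. Otherwise $Z$ is an $\RCD(0,N-l)$ space. By \eqref{eq:threshold2}, Proposition \ref{prop:green} applies to it with exponents $N-l$, $D-l$ and $s-l$. The resulting set $S\subset Z$ has $\HH^{s-l}(S)=0$, so $\HH^s(\R^l\times S)=0$.

By $(V_{s,D})$ on $Y$, for $\HH^s$-a.e.\ $(a,z)\in Y$ we have $\liminf_{r\to0} r^{l-D}\meas_Z(B(z,r))>0$ and $z\notin S$. Hence $z\in\GG_1(Z)$. Take a harmonic function witnessing this, and adjoin the coordinates of $\R^l$. The matrix $E_u$ of the resulting map is diagonal, and doubling shows that \eqref{eq:G} holds at $(a,z)$.

\textbf{Step 3.} Choose $s'$ with $\max\{0,D-2\}<s'<s$. Then $Y$ satisfies \eqref{eq:hyp} almost everywhere, with $l+1$ in place of $k$. Let $c$ be the constant attached to $\eta$ by $(V_{s,D})$ on $X$, and apply Lemma \ref{lem:stab}. For a large $j$, every $y\in B(x,1)\subset X_j$ outside a set of content $2\eta$ admits a harmonic map $u$ into $\R^{l+1}$ with
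\[
|E_u(y,r_a)-I|\le\delta,\qquad h_u(y,r)^2\le c^{-1}\delta r^{s'+2-D}\quad\text{for all }r\le r_a.
\]
If $\delta$ was chosen small, Lemma \ref{lem:persist} gives $|E_u(y,r)-I|\le1/2$ for all $r\le r_a$. So $y\in\GG_{l+1}(X_j)$, contradicting \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $s>N-2$ and choose $N'\in(N,s+2)$. Regard $X$ as an $\RCD(K,N')$ space, and apply Theorem \ref{thm:rank} with $D=N'$ and $k=\lfloor N\rfloor-2$. This proves the statement. It also shows that
\begin{equation}\label{eq:rankA}
\HH^s\big(X\setminus\GG_{\lfloor N\rfloor-1}(X)\big)=0\qquad\text{for every }s>N-2,
\end{equation}
which we record for later use.
\end{proof}

\subsection{Improvement under a two-sided Ricci bound}\label{sec:twosided}

Here $n\ge4$. Our aim is to verify $(V_{s,D})$ with some $D<n$ and $s<n-2$. The obstruction would be a collapsed cone $\R^{n-2}\times[0,\infty)$, and we rule it out first. The next proposition needs orientability, as thin flat M\"obius bands show.

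\begin{proposition}\label{prop:rigid}
Let oriented manifolds $(M_j^n,o_j)$ with $\sup|\Ric|\to0$ converge to $\R^{n-2}\times Z$.
\begin{itemize}
\item[(i)] If the sequence is non collapsed, $Z$ is a flat plane, cylinder or torus, and the harmonic radii at $o_j$ are bounded below.
\item[(ii)] If it is collapsed, $Z$ is a point, a circle or a line, and the limit measure is a multiple of the Riemannian volume.
\end{itemize}
\end{proposition}

\begin{proof}
In case (i) the singular set is invariant under $\R^{n-2}$, so it is empty by Theorem \ref{thm:CN}. The limit is smooth, orientable and Ricci flat. Hence $Z$ is a complete orientable flat surface.

In case (ii), $Z$ is a point or an $\RCD(0,2)$ space of dimension one. By \cite{KL} it is then a line, circle, half-line or segment. Its measure has a locally concave density, which must be constant on the line and on the circle. It remains to exclude that $Z$ has an endpoint. If it does, we blow up there. So we may assume that $(M_j,o_j)$ converges to $(\mathbb H,0)$, where $\mathbb H:=\R^{n-2}\times[0,\infty)$.

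Call \emph{model} a product of $\R^{n-2}$ with one of the six spaces listed in the statement. The models are the quotients $\R^{n-2}\times(\R^2/\Gamma)$ by closed subgroups $\Gamma$, so they form a compact class, and none has boundary. Fix $\eta>0$ such that their unit balls have pointed Gromov--Hausdorff distance more than $2\eta$ from $B^{\mathbb H}(0,1)$.

\textbf{Step 1. A good slice.} Take $\delta_j$-splitting maps $u_j:B(o_j,2)\to\R^{n-2}$ with $\delta_j\to0$ and $u_j(o_j)=0$. Apply Theorem \ref{thm:slice} at scale one and, after rescaling, at a scale tending slowly to $0$. With Sard's theorem, we find regular values $y_j$ such that $\Sigma_j:=u_j^{-1}(y_j)\cap B(o_j,1)$ satisfies conclusion (ii) of that theorem with $\eps_j\to0$, and contains a point $x_j^0$ with $\dist(x_j^0,o_j)\to0$.

For $x\in\Sigma_j\cap \bar B(o_j,1/2)$ and $r\le1/4$, put $u_{x,r}:=E_{u_j}(x,r)^{-1/2}(u_j-y_j)$. The function $|u_{x,r}|$ is unchanged under linear changes of $u_j-y_j$. Say that $(x,r)$ is \emph{full} if
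\[
\dist(w,\Sigma_j)<|u_{x,r}(w)|+r/10\qquad\text{for all }w\in\bar B(x,r).
\]
Say that $(x,r)$ is \emph{bad} if it is not full, or if $B(x,r)$ has pointed distance less than $\eta r$ from $B^{\mathbb H}(0,r)$.

For fixed $j$, no pair with sufficiently small radius is bad, because $M_j$ is smooth and $y_j$ is a regular value. On the other hand $(x_j^0,t_j)$ is bad for some $t_j\to0$. Starting from it and passing repeatedly to nearby bad pairs of at most half the radius, we reach a bad pair $(x_j,r_j)$ with $r_j\le t_j$ and $\dist(x_j,x_j^0)\le20t_j$, such that
\begin{equation}\label{eq:pick}
\text{no pair $(x,r)$ with $\dist(x,x_j)\le10r_j$ and $r\le r_j/2$ is bad.}
\end{equation}

\textbf{Step 2. Blow-up.} Use the slicing property on $B(x_j,R_jr_j)$, with $R_j\to\infty$ slowly, and then (P5). Along a subsequence, $(M_j,r_j^{-1}\dist,x_j)\to(\R^{n-2}\times Z',(0,z'))$, and suitable maps $r_j^{-1}A_j(u_j-y_j)$ converge to the projection $\pi$ on $\R^{n-2}$. Their matrices $E$ tend to $I$ in mean on bounded balls. Hence $r_j^{-1}|u_{x_j',tr_j}|\to|\pi|$ locally uniformly, whenever $t>0$ and $x_j'\in\Sigma_j$ converge. We may assume that $\Sigma_j$ converges to $\{0\}\times\Sigma$, where $\Sigma\subset Z'$ is closed and contains $z'$.

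By \eqref{eq:pick}, for $z\in\Sigma\cap B(z',9)$ and $t\le1/2$, every $w\in B(z,t)\subset Z'$ has $\dist(w,\Sigma)\le t/10$. Suppose that $w\in B(z',5)$ has $0<\dist(w,\Sigma)<1/4$. Taking for $z$ a nearest point and $t=2\dist(w,\Sigma)$ gives a contradiction. Since $B(z',5)$ is connected, it is contained in $\Sigma$.

It follows that $(x_j,r_j)$ is full for large $j$. As it is bad, the unit ball of $\R^{n-2}\times Z'$ is within $\eta$ of $B^{\mathbb H}(0,1)$, so it is not the unit ball of a model. By the first two paragraphs of the proof, $Z'$ is a half-line or a segment, with an endpoint $z''$ at distance at most $1$ from $z'$. Then $z''\in\Sigma$, and small balls about $(0,z'')$ are isometric to balls about $0$ in $\mathbb H$. This contradicts \eqref{eq:pick}.
\end{proof}

\begin{corollary}\label{cor:dich}
For every $\theta>0$ there is $\delta=\delta(n,\theta)\in(0,1)$ with the following property. Let $M^n$ be oriented with $|\Ric|\le\delta$, and let $r\le1$. Let $u:B(x,r/\delta)\to\R^{n-2}$ be harmonic with $\fint_{B(x,t)}|E_u-I|\le\delta$ for all $r\le t\le r/\delta$. Then either the harmonic radius at $x$ is at least $\delta r$, or
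\[
\vol(B(x,r/2))\ge2^{-(n-1+\theta)}\vol(B(x,r)).
\]
\end{corollary}

\begin{proof}
Rescale a contradicting sequence to $r=1$. By (P5) it subconverges to $\R^{n-2}\times Z$. In case (i) of Proposition \ref{prop:rigid} the first alternative holds eventually. In case (ii) the limit is a flat manifold of dimension at most $n-1$ with a multiple of its volume, so the second one does.
\end{proof}

Let $\MM_n$ be the class of collapsed limits of oriented $n$-manifolds with $|\Ric|\le n-1$. It is closed under change of base point, dilation by factors at least one, and limits. The counting argument below is borrowed from \cite{CN13}.

\begin{proposition}[Volume gap]\label{prop:gap}
There is $\kappa=\kappa(n)\in(0,1)$ such that every $X\in\MM_n$ satisfies $(V_{s,n-\kappa})$ for all $s>n-5/2$.
\end{proposition}

\begin{proof}
Let $v_{-1}(r)$ be the volume of an $r$-ball in hyperbolic $n$-space. The function $\Theta(x,r):=\log\big(\meas(B(x,r))/v_{-1}(r)\big)$ is nonincreasing in $r$.

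\textbf{Step 1.} We claim that there is $C_0=C_0(n)$ such that for each $\lambda\in(0,1/2)$ some integer $m\ge1$ has the following property. If $X\in\MM_n$, $z\in X$ and $t\le\lambda^m$, then
\[
P:=\{x\in B(z,t):\Theta(x,\lambda^mt)-\Theta(x,\lambda^{-m}t)\le1/m\}
\]
is covered by at most $C_0\lambda^{3-n}$ balls of radius $\lambda t$.

Otherwise let $m\to\infty$ and rescale counterexamples by $t^{-1}$. They subconverge to a collapsed limit $Y$ of oriented manifolds with $\sup|\Ric|\to0$. The sets $P$ subconverge to a nonempty set $P_\infty$. For $x\in P_\infty$ the ratio $\meas(B(x,r))/r^n$ is constant in $r$, so $Y$ is a metric cone with vertex $x$ \cite{DPG}.

Write $Y=\R^k\times Y'$, where $Y'$ contains no line. Two distinct vertices of a cone lie on a line, and every line of $Y$ has constant projection on $Y'$. Hence $P_\infty\subset\R^k\times\{y'\}$ for some $y'$. If $k\ge n-2$, Proposition \ref{prop:rigid}(ii) contradicts the exact volume growth $r^n$. So $k\le n-3$, and $P_\infty$ is covered by $C_0\lambda^{3-n}$ balls of radius $\lambda/2$. This is a contradiction.

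\textbf{Step 2.} Enlarge $C_0$ so that any ball of radius $t\le1$ is covered by $C_0\lambda^{-n}$ balls of radius $\lambda t$. Fix $\lambda$ with $2C_0\le\lambda^{-1/4}$, then $m$ from Step 1, and then $\kappa$ with $6m^2\kappa|\log\lambda|\le1/4$. For $R\le1$ and $J\ge1$ let
\[
F_J:=\{x\in B(o,R):\Theta(x,\lambda^JR)-\Theta(x,R)\le\kappa J|\log\lambda|\}.
\]
Call $i\in\{0,\dots,J-1\}$ \emph{pinched} for $x$ if $m\le i\le J-m$ and $\Theta(x,\lambda^{i+m}R)-\Theta(x,\lambda^{i-m}R)\le1/m$. By monotonicity, a point of $F_J$ has at most $b:=2m+2m^2\kappa J|\log\lambda|$ indices that are not pinched.

Split $F_J$ into at most $2^J$ classes according to the set of pinched indices. Cover each class successively by balls of radii $R,\lambda R,\dots,\lambda^JR$, using Step 1 at the pinched indices. The total number of balls of radius $\lambda^JR$ is at most
\[
(2C_0)^J\lambda^{(3-n)J}\lambda^{-3b}\le C(n)\lambda^{-(n-5/2)J}.
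\]
Thus $\HH^s_\infty(\bigcup_{J\ge J_0}F_J)\le\eta R^s$ for some $J_0=J_0(n,s,\eta)$. The other points of $B(o,R)$ satisfy $\meas(B(x,\lambda^JR))\ge c(n)\lambda^{(n-\kappa)J}\meas(B(o,R))$ for all $J\ge J_0$. The remaining radii are handled by monotonicity of the measure.
\end{proof}

Theorem \ref{thm:rank}, with $N=n$, $D=n-\kappa$ and $k=n-3$, now gives
\begin{equation}\label{eq:rankB}
\HH^s(X\setminus\GG_{n-2}(X))=0\qquad\text{for every }X\in\MM_n\text{ and }s>n-2-\kappa/2.
\end{equation}

\section{Curvature bounds}\label{sec:curv}

We first estimate the curvature on the sets produced by Lemma \ref{lem:stab}. Their complement has small content, and we shall absorb its contribution by scaling.

\subsection{An $\eps$-regularity result for collapsed balls}

Think of a unit ball of small volume $V$ that fibres in circles of length $V$. Elliptic estimates on the scale of the fibres would at best give an $L^1$ bound for $\Rm$. To go beyond it, we work on the larger scale $V^{1-\theta}$.

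\begin{proposition}\label{prop:eps}
Let $n\ge4$ and $\theta:=\frac1{18(n+1)}$. There are $\eps_0,C>0$, depending only on $n$, with the following property. Let $M^n$ be oriented with $|\Ric|\le\eps_0$, and let $U\subset M$ be a Borel set with $\diam U\le1/10$. Let $u$ be a map into $\R^{n-2}$. Assume that, for each $x\in U$, $u$ is harmonic on $B(x,1)$ and
\[
V_x:=\vol(B(x,1))\le\eps_0,\qquad|E_u(x,1)-I|\le\eps_0,\qquad\int_{B(x,r)}|\Hess u|^2\le\eps_0r^{n-5/2}V_x
\]
for all $r\le1$. Then $\int_U|\Rm|^p\di\vol\le C$ for $1\le p\le1+\theta$.
\end{proposition}

\begin{proof}
Let $\delta=\delta(n,\theta)$ be given by Corollary \ref{cor:dich}. The constants $c,C$ below depend only on $n$, and $\eps_0$ is chosen last. Fix $x\in U$, and put $V:=V_x$ and $\ell=\ell_x:=V^{1-\theta}\le1/4$. The first two steps show that
\begin{equation}\label{eq:pointwise}
|E_u-I|\le1/2\quad\text{and}\quad|\Hess u|\le C/\ell\qquad\text{on }B(x,\ell).
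\end{equation}

\textbf{Step 1.} Fix $y\in B(x,\ell)$ and let $r_i:=2^{-i}$. Let $i_0$ be the least index with $r_{i_0}\le\delta/2$. By Bishop--Gromov there is $c_0=c_0(n)>0$ such that
\begin{equation}\label{eq:lower}
\vol(B(y,r_i))\ge c_0r_i^{n-1+\theta}V
\end{equation}
for $1\le i\le i_0$. Let $J\ge i_0$ be the largest index such that \eqref{eq:lower} holds for all $1\le i\le J$, and put $\rho:=r_J$. Since $\vol(B(y,r))\le Cr^n$ for $r\le1$, this index exists and
\[
\rho\ge cV^{1/(1-\theta)}\ge cV^{1+2\theta}.
\]

For $1\le i\le J$, the inclusion $B(y,r_i)\subset B(x,r_i+\ell)$ gives
\[
h_u(y,r_i)^2\le C\eps_0\max\{r_i,\ell\}^{n-5/2}r_i^{3-n-\theta}.
\]
We have $(1-\theta)(n-\frac52)-(1+2\theta)(n-3+\theta)\ge\frac12-3n\theta\ge\frac13$, so $\ell^{n-5/2}\rho^{3-n-\theta}\le CV^{1/3}$. Therefore
\begin{equation}\label{eq:hdecay}
h_u(y,r_i)^2\le
\begin{cases}
C\eps_0\,r_i^{1/3}&\text{if }r_i\ge\ell,\\
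C\eps_0V^{1/3}\rho/r_i&\text{if }r_i\le\ell.
\end{cases}
\end{equation}
Thus $\sum_{i=1}^Jh_u(y,r_i)\le C\sqrt{\eps_0}$. Moreover $|E_u(y,1/2)-I|\le C\sqrt{\eps_0}$, by \eqref{eq:poinc} on $B(x,1)$. Lemma \ref{lem:persist} yields
\begin{equation}\label{eq:split}
\fint_{B(y,t)}|E_u-I|\le C\sqrt{\eps_0}\le\delta\qquad\text{for }\rho\le t\le1/2.
\end{equation}
Since \eqref{eq:lower} holds at $J$ and fails at $J+1$, the second alternative of Corollary \ref{cor:dich} fails at radius $\rho$. So the harmonic radius at $y$ is at least $\delta\rho$.

\textbf{Step 2.} Rescale the metric and $u$ by $\rho^{-1}$. By \eqref{eq:split} and Schauder estimates in harmonic coordinates, $u-u(y)$ is bounded in $C^{2,1/2}$ on a ball of radius $c$ about $y$. In particular $E_u$ is $C$-Lipschitz there, and \eqref{eq:split} gives $|E_u(y)-I|\le1/2$ if $\eps_0$ is small.

The norm $f$ of the rescaled Hessian is bounded in $C^{1/2}$. Hence $f\ge f(y)/2$ on a ball of radius $cf(y)^2$, and so $f(y)^{2n+2}\le Ch_u(y,\rho)^2$. In the original scale,
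\[
|\Hess u|(y)\le C\rho^{-1}\min\{1,h_u(y,\rho)^{1/(n+1)}\}.
\]
If $\rho\ge\ell$, this is at most $C/\ell$. If $\rho\le\ell$, then by \eqref{eq:hdecay} it is at most $CV^{-1-2\theta+1/(6n+6)}=CV^{\theta-1}=C/\ell$. This proves \eqref{eq:pointwise}.

\textbf{Step 3.} Lemma \ref{lem:appB} and \eqref{eq:pointwise} give
\[
\int_{B(x,\ell_x/2)}|\Rm|^2\le C\int_{B(x,\ell_x)}\big(1+\ell_x^{-2}|\Hess u|^2\big)\qquad\text{for every }x\in U.
\]
Fix $x_0\in U$ and now write $V=V_{x_0}$, $\ell=\ell_{x_0}$. All the radii $\ell_x$ are comparable to $\ell$. So $U$ can be covered by balls $B(x,\ell_x/2)$, $x\in U$, whose doubles have bounded overlap and lie in $B(x_0,1)$. Summing, we obtain $\int_U|\Rm|^2\le C\ell^{-2}V$. By H\"older's inequality,
\[
\int_U|\Rm|^p\le CV\ell^{-p}=CV^{1-p(1-\theta)}\le C.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
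A unit ball of the orientation double cover projects onto the corresponding unit ball of $M$. So we may assume that $M$ is oriented, and that $n\ge2$. In Theorem \ref{thm:B} we may also assume $n\ge4$, since otherwise $|\Rm|\le C|\Ric|$.

For Theorem \ref{thm:A} let $Q:=|\Ric|$ and $0<p<1$. For Theorem \ref{thm:B} let $Q:=|\Rm|$ and $p:=1+\min\{\theta,\kappa/8\}$. In both cases put $s:=n-2p$, so that $r^{-s}\int_{B(x,r)}Q^p$ is scale invariant.

\textbf{Step 1. Choice of a ball.} Let $A$ be the supremum of $r^{-s}\int_{B(x,r)}Q^p$ over all balls with $\dist(x,o)+2r\le2$. It is finite, since $M$ is smooth and $s<n$. We have to bound it uniformly.

Suppose that $A=A_j\to\infty$ along a sequence of manifolds. Choose balls realizing at least $A_j/2$, and rescale them to unit radius. The Ricci bounds are preserved, and we obtain $(M_j,o_j)$ with
\begin{equation}\label{eq:extremal}
\int_{B(o_j,1)}Q^p\ge\frac{A_j}2,\qquad\int_{B(x,r)}Q^p\le A_jr^s\quad\text{for }x\in B(o_j,1),\ r\le\tfrac12 .
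\end{equation}
Fix $\eta:=2^{-2s-3}$. A subset of $B(o_j,1)$ of $\HH^s_\infty$-content at most $\eta$ is covered by balls centred in $B(o_j,1)$ whose radii satisfy $\sum\rho_i^s\le2^{s+1}\eta=2^{-s-2}$. By \eqref{eq:extremal}, it contributes at most $A_j/4$ to the integral of $Q^p$.

Pass to a subsequence with $(M_j,o_j)\to(Y,o)$. We shall apply Lemma \ref{lem:stab} and prove that $\int_{U_{j,a}}Q^p\le C(n)$ for large $j$. The number of sets $U_{j,a}$ does not depend on $j$. So this gives $A_j/2\le A_j/4+O(1)$, a contradiction.

\textbf{Step 2. Theorem \ref{thm:A}.} Here $s>n-2$. Fix $s'\in(n-2,s)$. By \eqref{eq:rankA} and Bishop--Gromov, Lemma \ref{lem:stab} applies with $k=n-1$. For $x\in U_{j,a}$ and $u=u_{j,a}$, property (ii) and Bishop--Gromov give
\[
h_u(x,r)^2\le C(n)\delta r^{s'+2-n}\qquad\text{for all }r\le r_a.
\]
If $\delta$ is small, Lemma \ref{lem:persist} and the smoothness of $u$ give $|E_u(x)-I|\le1/2$ on $U_{j,a}$. Rescale the metric and $u$ by $r_a^{-1}$. Apply Lemma \ref{lem:appA} about any point of $U_{j,a}$, and use $Q^p\le1+Q$. Scaling back, we obtain $\int_{U_{j,a}}Q^p\le C(n)r_a^s\le C(n)$.

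\textbf{Step 3. Theorem \ref{thm:B}.} By \eqref{eq:extremal} and Theorem \ref{thm:CN}, the sequence is collapsed, so $Y\in\MM_n$. Put $s':=n-2-\kappa/2$. Then $n-5/2<s'<s$ and $s'+2>n-\kappa$. By \eqref{eq:rankB} and Proposition \ref{prop:gap}, Lemma \ref{lem:stab} applies with $k=n-2$. We take $\delta:=\eps_0/n$. For $x\in U_{j,a}$, $u=u_{j,a}$ and $t\le1$, properties (ii) and (iii) give
\[
r_a^2\int_{B(x,tr_a)}|\Hess u|^2\di\vol\le\delta t^{s'}\vol(B(x,r_a))\le\eps_0t^{n-5/2}\vol(B(x,r_a)).
\]
Moreover $r_a^{-n}\vol(B(x,r_a))\to0$ uniformly in $x$, because $r_a$ does not depend on $j$. After rescaling by $r_a^{-1}$, all the hypotheses of Proposition \ref{prop:eps} hold for large $j$. Hence $\int_{U_{j,a}}Q^p\le C(n)r_a^s\le C(n)$.
\end{proof}

We end with two consequences and an example.

\begin{corollary}\label{cor:sing}
Let $X$ be any pointed limit of $n$-manifolds with $\Ric\ge-(n-1)$, $n\ge2$. The set of points where the tangent cone is not unique and Euclidean has Hausdorff dimension at most $n-2$.
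\end{corollary}

\begin{proof}
The non collapsed case is in \cite{CC}. In the collapsed case all tangent cones have dimension at most $n-1$. So those that split off $\R^{n-1}$ are equal to $\R^{n-1}$, and Theorem \ref{thm:C} applies.
\end{proof}

\begin{corollary}
Let $M^n$ be complete with $\Ric\ge0$, and let $R>0$.
\begin{itemize}
\item[(i)] For $0<p<1$ we have $\int_{B(o,R)}\Scal^p\le C(n,p)R^{n-2p}$. If $\Scal$ is bounded, then for every $\eps>0$ we have $\int_{B(o,R)}\Scal=O(R^{n-2+\eps})$ as $R\to\infty$.
\item[(ii)] If $\Ric=0$, then, with $p=p(n)>1$ as in Theorem \ref{thm:B},
\[
R^{2-n}\int_{B(o,R)}|\Rm|\di\vol\le C(n)\Big(\frac{\vol(B(o,R))}{R^n}\Big)^{1-1/p}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
Rescale Theorems \ref{thm:A} and \ref{thm:B}. In (i) use $\Scal\le(\sup\Scal)^{1-p}\Scal^p$, and in (ii) use H\"older's inequality.
\end{proof}

\begin{remark}\label{rm:GH}
Theorem \ref{thm:B} fails for $p>3/2$ when $n\ge4$. Place $k=m^3$ points $x_i$ on a cubic grid in the unit cube of $\R^3$. Consider the Ricci flat Gibbons--Hawking metric with potential $1+\frac1{2k}\sum_i|x-x_i|^{-1}$ and circle period $2\pi/k$. The $k$ fixed points of the circle action lie in a set whose diameter is bounded independently of $k$. After dilation by $k$, the metric about each of them subconverges smoothly to a Taub--NUT metric, so each contributes at least $ck^{2p-4}$ to $\int|\Rm|^p$. Hence some unit ball has $\int|\Rm|^p\ge ck^{2p-3}$. Products with $\R^{n-4}$ cover the higher dimensions.
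\end{remark}

\appendix
\section{Appendix}

We prove the two integral inequalities on smooth manifolds used above. Both are Bochner type computations, and the second follows the way curvature is recovered from harmonic functions in \cite{JN}. Constants depend only on $n$.

\begin{lemma}\label{lem:appA}
Let $M^n$ be oriented with $\Ric\ge-(n-1)$, and let $u:B(x,1)\to\R^{n-1}$ be harmonic with $|E_u(x,1)-I|\le1$. Then
\[
\int_{B(x,1/8)\cap\{|E_u-I|\le1/2\}}|\Ric|\di\vol\le C\vol(B(x,1)).
\]
\end{lemma}

\begin{proof}
Write $V=\vol(B(x,1))$. By (P1) and (P3), $|\nabla u|\le C$ on $B(x,1/2)$. Let $0\le\chi\le1$ be a Cheeger--Colding cut-off function, supported in $B(x,1/2)$ and equal to $1$ on $B(x,1/8)$, with $|\nabla\chi|+|\Delta\chi|\le C$. Bochner's formula gives
\[
\int\chi^2\big(|\Hess u^a|^2+\Ric(\nabla u^a,\nabla u^a)\big)=\frac12\int\Delta(\chi^2)|\nabla u^a|^2\le CV.
\]
In view of the lower Ricci bound, each of the two terms has integral at most $CV$.

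Let $\xi$ be the vector field dual to $*(du^1\wedge\dots\wedge du^{n-1})$. It is divergence free and orthogonal to every $\nabla u^a$. It satisfies $|\xi|^2=\det E_u$, and $|\nabla\xi|\le C|\Hess u|$ on $B(x,1/2)$. Yano's identity $\operatorname{div}(\nabla_\xi\xi)=\Ric(\xi,\xi)+\operatorname{tr}(\nabla\xi\circ\nabla\xi)$ gives
\[
\int\chi^2\Ric(\xi,\xi)\le\int\big(\chi^2|\nabla\xi|^2+2\chi|\nabla\chi||\xi||\nabla\xi|\big)\le CV.
\]
Where $|E_u-I|\le1/2$, the tensor $\xi\otimes\xi+\sum_a\nabla u^a\otimes\nabla u^a$ has all eigenvalues at least $2^{1-n}$. Contracting it with the nonnegative tensor $\Ric+(n-1)g$ concludes the proof.
\end{proof}

\begin{lemma}\label{lem:appB}
Let $n\ge4$, and let $u:B(x,\ell)\subset M^n\to\R^{n-2}$ be harmonic with $|E_u-I|\le1/2$ everywhere. Then
\[
\int_{B(x,\ell/2)}|\Rm|^2\le C\int_{B(x,\ell)}\big(|\Hess u|^4+\ell^{-2}|\Hess u|^2+|\Ric|^2\big).
\]
\end{lemma}

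\begin{proof}
Put $T:=\Hess u$. Take an orthonormal frame whose first $n-2$ vectors span the gradients $\nabla u^a$. By the Ricci identity, every component of $\Rm$ involving one of these vectors is bounded by $C|\nabla T|$. The remaining component is $\sec(e_{n-1},e_n)=\Ric(e_n,e_n)-\sum_{a\le n-2}\sec(e_a,e_n)$. Hence
\begin{equation}\label{eq:alg}
|\Rm|\le C(|\nabla T|+|\Ric|).
\end{equation}

Commuting derivatives and using the contracted second Bianchi identity, we have $\Delta T=\Rm*T+\nabla\Ric*\nabla u$, where $*$ denotes linear combinations of contractions. Let $\chi$ be a cut-off function with compact support in $B(x,\ell)$, equal to $1$ on $B(x,\ell/2)$, with $|\nabla\chi|\le C/\ell$. Multiply by $\chi^2T$ and integrate by parts, also in the term containing $\nabla\Ric$. Since $|\nabla u|\le C$, we get
\[
\int\chi^2|\nabla T|^2\le C\int\Big(\chi^2|\Rm||T|^2+\chi|\nabla\chi||T|\big(|\nabla T|+|\Ric|\big)+\chi^2|\Ric||\nabla T|\Big).
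\]
By \eqref{eq:alg} and Young's inequality, $\int\chi^2|\nabla T|^2\le C\int(\chi^2|T|^4+|\nabla\chi|^2|T|^2+\chi^2|\Ric|^2)$. A second use of \eqref{eq:alg} concludes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AH} L. Ambrosio, S. Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
\bibitem{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem{BB} A. Bj\"orn, J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS, 2011.
\bibitem{BPS} E. Bru\`e, E. Pasqualetto, D. Semola, \emph{Rectifiability of the reduced boundary for sets of finite perimeter over $\RCD(K,N)$ spaces}, J. Eur. Math. Soc. 25 (2023).
\bibitem{BS} E. Bru\`e, D. Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).
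\bibitem{CC} J. Cheeger, T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem{CN13} J. Cheeger, A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).
\bibitem{CN15} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{CT} J. Cheeger, G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem{Ch} H. Cheng, \emph{Unbounded normalized scalar curvature integrals in dimension four}, arXiv:2609.10323.
\bibitem{CoN} T. H. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem{DPG} G. De Philippis, N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).
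\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Gi13} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.
\bibitem{Gi18} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem{GV} N. Gigli, I. Y. Violo, \emph{Monotonicity formulas for harmonic functions in $\RCD(0,N)$ spaces}, J. Geom. Anal. 33 (2023).
\bibitem{Han} B.-X. Han, \emph{Ricci tensor on $\RCD^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018).
\bibitem{HZ} T. Hao, J. Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.
\bibitem{Ji} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).
\bibitem{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).
\bibitem{JN} W. Jiang, A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
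\bibitem{KL} Y. Kitabeppu, S. Lakzian, \emph{Characterization of low dimensional $\RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).
\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem{Na} A. Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA 16 (2020), 104.
\bibitem{NZ} A. Naber, R. Zhang, \emph{Topology and $\eps$-regularity theorems on collapsed manifolds with Ricci curvature bounds}, Geom. Topol. 20 (2016).
\bibitem{PW} J. Pan, G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).
\bibitem{Pe} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009).
\bibitem{Ra} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).
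\bibitem{Ren} T. Ren, \emph{The regular set of Ricci limit spaces}, arXiv:2610.41449.
\bibitem{SW} E. M. Stein, G. Weiss, \emph{On the theory of harmonic functions of several variables. I}, Acta Math. 103 (1960).
\bibitem{Xu} G. Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.
\bibitem{Yau} S.-T. Yau, \emph{Open problems in geometry}, in Chern, a great geometer of the twentieth century, International Press, 1992.
\end{thebibliography}
\end{document}
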